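\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}

\begin{document}
\begin{center}
{\Large\bf Nonexistence of small solitary water waves\\[0.5ex] in generic channels of variable depth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study steady gravity waves in a straight channel whose depth varies across the channel. Formal long wave theory predicts a solitary wave of Korteweg--de Vries type for every cross-section. We prove that, for an open and dense set of depth profiles, the three-dimensional water wave problem has no such solution. The obstruction is exponentially small in the long wave parameter. Its leading coefficient is a Stokes constant, which we show to be generically nonzero.
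\end{abstract}

\section{Introduction}\label{s:intro}
This paper is concerned with irrotational gravity waves on an ideal fluid in a straight channel whose cross-section need not be a rectangle. Let $x$, $y$, and $z$ be the longitudinal, transverse, and vertical coordinates. We choose units in which the gravitational constant is $1$ and the still water surface has width $\pi$. The cross-section at rest is a bounded Lipschitz domain $\Omega\subset\{z<0\}$. We assume that the walls are vertical near the waterline, that is,
\[
\Omega\cap\{z>-d\}=(0,\pi)\times(-d,0)\quad\text{for some }d>0,
\]
and that they continue vertically above it. The main example is $\Omega_h=\{0<y<\pi,\ -h(y)<z<0\}$. For a wave traveling to the left with speed $c$, the elevation $\eta(x,y)$ and the velocity potential $\phi(x,y,z)$ satisfy
\begin{equation}\label{ww}
\begin{cases}
\Delta\phi=0&\text{in the fluid region }D_\eta,\\
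\partial_n\phi=0&\text{on the walls and the bottom},\\
\phi_z=(c+\phi_x)\eta_x+\phi_y\eta_y&\text{on }z=\eta,\\
c\phi_x+\frac12|\nabla\phi|^2+\eta=0&\text{on }z=\eta.
\end{cases}
\end{equation}
Put $c_0^2=|\Omega|/\pi$ and $\gamma=\pi^{-1}\int_\Omega|\nabla\Gamma|^2>0$, where $\Delta\Gamma=1$ in $\Omega$, $\Gamma_z=c_0^2$ on $z=0$, and $\partial_n\Gamma=0$ on the rest of $\partial\Omega$. A. S. Peters \cite{Peters} and D. H. Peregrine \cite{Peregrine} derived formally, for an arbitrary cross-section, a solitary wave which in this notation is
\begin{equation}\label{kdv}
c^2=c_0^2+4\gamma\eps^2,\qquad \eta\simeq\eta_K(x)=4\gamma\eps^2\sech^2(\eps x),\qquad 0<\eps\ll1.
\end{equation}
We ask whether it approximates an exact solution.

In order to state our results, we parametrize the speed by $\eps$ as in \eqref{kdv}. We say that a solution to \eqref{ww} is \emph{of KdV type with constant $M$} if $\nabla\phi\in L^2(D_\eta)$, if $\eta$ and $\phi$ are $C^2$ up to the boundary in $\{z\ge-d/2\}$, and if in this region
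\begin{equation}\label{class}
|\eta|+|\nabla\eta|+|\nabla^2\eta|+|\nabla\phi|+|\nabla^2\phi|\le\frac{M\eps^2}{1+\eps|x|}.
\end{equation}
No symmetry, sign condition, or closeness to $\eta_K$ is required. In Section \ref{s:as} we associate with $\Omega$ a Stokes constant $S(\Omega)$, which is defined through a Volterra equation that does not contain $\eps$.

\begin{theorem}\label{thm1}
Suppose that $S(\Omega)\ne0$. For any $M>0$ there exists $\eps_0>0$ such that, for $0<\eps\le\eps_0$, the only solution to \eqref{ww} of KdV type with constant $M$ is the state of rest.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\mathcal H=\{h\in C^1[0,\pi]\,|\,h>0\}$.
\begin{enumerate}
\item[{\rm(i)}] We have $S(\Omega_h)\neq0$ for all $h$ in an open and dense subset of $\mathcal H$.
\item[{\rm(ii)}] There is a discrete set $\mathcal D\subset(0,\infty)$ with the following property. If $h_0\in(0,\infty)\setminus\mathcal D$ and $b\in C^1[0,\pi]$ satisfies $\int_0^\pi b\cos y\,{\rm d}y\ne0$, then $S(\Omega_{h_0+sb})\ne0$ for all sufficiently small $s\neq0$.
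\end{enumerate}
\end{theorem}

\begin{remark}\rm
Every nonconstant monotone $b$ is allowed in (ii). Thus, apart from exceptional aspect ratios, an arbitrarily slight transverse tilt of the bottom destroys the small solitary waves of a rectangular channel.
\end{remark}

\begin{remark}\label{rem:sym}\rm
If $S(\Omega_h)\ne0$, then the conclusion of Theorem \ref{thm1} also holds in any channel made of finitely many copies of $\Omega_h$ reflected in the side walls. In particular, it holds for generic symmetric channels, and the wave need not be assumed symmetric.
\end{remark}

\begin{remark}\rm
We do not prove nonexistence for every nonconstant depth. We also make no claim about sloping shorelines, about waves outside the class \eqref{class}, or about the existence of waves with oscillatory tails.
\end{remark}

Let us describe the earlier work. For the rectangular channel, K. O. Friedrichs and D. H. Hyers \cite{FH} proved that \eqref{kdv} is the leading term of an exact solution, and their waves satisfy \eqref{class}. For other cross-sections, the long wave theory was compared with experiments by Peregrine \cite{Peregrine2} and extended by M. H. Teng and T. Y. Wu \cite{TengWu}. D. I. Ketcheson and G. Russo \cite{KR} computed related waves for the shallow water equations. R. N. Ibragimov and D. E. Pelinovsky \cite{IP} showed that infinitely many transverse modes travel at the speed of the solitary wave. They suggested that in a channel of variable depth the wave is therefore always surrounded by oscillations. Theorems \ref{thm1} and \ref{thm2} confirm, for generic depth profiles, that it cannot decay. To our knowledge, neither existence nor nonexistence of these waves was known for any nonconstant depth.

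E. Lokharu and D. Nilsson \cite{LN} excluded fully localized gravity waves over a flat bottom by an integral identity. The obstruction in a channel is of a different kind, since \eqref{ww} can be solved up to an exponentially small error (Proposition \ref{p:app}). Obstructions of this size were established by S. M. Sun \cite{Sun} for two-dimensional waves with Bond number slightly below $1/3$, and by O. M. L. Gomide, M. Guardia, T. M. Seara, and C. Zeng \cite{GGSZ} for breathers of generic semilinear Klein--Gordon equations. Our combination of a Stokes constant criterion with analytic dependence on a parameter follows the pattern of \cite{GGSZ}. The additional difficulty here is that \eqref{ww} is quasilinear and not elliptic. We construct an approximate solution whose frequencies stay below the first resonance, and compare it with a hypothetical exact solution by a Rellich identity, which loses no derivatives. The idea of reading the Stokes constant off a Volterra equation in the wave number is taken from the formal method of T. R. Akylas and T.-S. Yang \cite{AY}. We also use a decreasing radius of analyticity, as in the abstract Cauchy--Kowalevski theorem \cite{Nishida}.

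The paper is organized as follows. Section \ref{s:lin} treats the linear problem, and Section \ref{s:nl} the nonlinear terms. In Section \ref{s:as} we construct the approximate solution and define $S(\Omega)$. In Section \ref{s:red} we reduce the equations for the difference between an exact and an approximate solution to an ordinary differential equation. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s:non} and \ref{s:S}, respectively.

\section{Linear problem}\label{s:lin}
We extend functions of $y$ to even $2\pi$-periodic functions, and $y$-components of vectors to odd ones. For $f=\sum_lf_l{\rm e}^{{\rm i}ly}$ we put
\[
(f,g)=\frac1\pi\int_0^\pi fg\,{\rm d}y,\qquad\bar f=(f,1),\qquad|f|_\rho=\sum_l{\rm e}^{\rho|l|}|f_l|,\qquad\rho_0=\frac d4.
\]
The Fourier transform in $x$ is normalized by $f=\int\hat f{\rm e}^{{\rm i}kx}{\rm d}k$, so that products become convolutions. Let $\cP_kf$ solve $(\partial_y^2+\partial_z^2-k^2)\cP_kf=0$ in $\Omega$, with the value $f$ on $z=0$ and zero normal derivative on the rest of $\partial\Omega$. The operator $G(k)f=\partial_z\cP_kf|_{z=0}$ satisfies
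\begin{equation}\label{form}
(G(k)f,g)=\frac1\pi\int_\Omega(\nabla\cP_kf\cdot\nabla\cP_kg+k^2\,\cP_kf\,\cP_kg).
\end{equation}

\begin{lemma}\label{l:G}
Near any bounded real interval of $k$, the operator $G(k)$ is holomorphic in $k^2$. In the cosine basis it is the sum of the diagonal matrix $\kappa_l\coth(\kappa_ld)$, where $\kappa_l^2=k^2+l^2$, and a matrix with entries $O({\rm e}^{-d(l+l')/3})$.
\end{lemma}

\begin{proof}
The analyticity follows from the variational problem for $\cP_kf$. Separation of variables in $-d<z<0$ gives
\[
(Gf)_l=\kappa_l\coth(\kappa_ld)f_l-\frac{\kappa_l}{\sinh(\kappa_ld)}(\cP_kf)_l\big|_{z=-d}.
\]
Since $\|\cP_kf\|_{H^1}\le C\|f\|_{H^{1/2}}$, the last term has entries $O((1+l)(1+l'){\rm e}^{-dl})$. By the symmetry of \eqref{form} we may interchange $l$ and $l'$ in this bound.
\end{proof}

In particular, $G(k)-|D_y|$ is bounded on every Sobolev space. For bounded $k$ and $\lambda$ and for $0\le\rho\le\rho_0$ we also obtain
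\begin{equation}\label{ell}
|f|_\rho+|\partial_yf|_\rho\le C\bigl(|(G(k)-\lambda)f|_\rho+\|f\|_{L^2}\bigr).
\end{equation}
By Rellich's theorem \cite[Theorem VII.3.9]{Kato}, a self-adjoint holomorphic family with fixed domain and compact resolvent has eigenvalues and an orthonormal eigenbasis which are analytic on the real axis. We denote those of $G(k)$ by $\lambda_n(k)$ and $Y_n(k)$, $n\ge0$, where $\lambda_0(0)=0$ and $\lambda_n(0)>0$ for $n\ge1$. Since $\cP_kf$ minimizes the integral in \eqref{form}, we have for $k>0$
\begin{equation}\label{mono}
\frac{\rm d}{{\rm d}k}\frac{(G(k)f,f)}{k^2}=-\frac2{\pi k^3}\int_\Omega|\nabla\cP_kf|^2<0\qquad(f\ne0\text{ real}).
\end{equation}
Hence each $\lambda_n/k^2$ has a negative derivative. Expanding in $k^2$, we find $\cP_kY_0=1+k^2(\Gamma+{\rm const.})+O(k^4)$ and
\begin{equation}\label{low}
\lambda_0=c_0^2k^2-\gamma k^4+O(k^6),\qquad Y_0=1+O(k^2).
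\end{equation}
By the min-max principle the second eigenvalue is $O(k)$ as $k\to\infty$. Therefore there is a smallest $k_*>0$ for which the set
\[
I_*=\{n\,|\,\lambda_n(k_*)=c_0^2k_*^2\}
\]
is nonempty. This set is finite and does not contain $0$. We call $k_*$ the first resonance.

Next, suppose that $\phi$ extends harmonically across $z=0$. Put $f=\phi|_{z=0}$ and $u=\nabla\phi|_{z=0}$, and let $v=(v_0,v_1,v_2,v_3)=(\eta,u)$. Then $\nabla\phi={\rm e}^{zT}u$, where $Tu=(\partial_xu_3,\partial_yu_3,-\partial_xu_1-\partial_yu_2)$. The two conditions on the free surface become
\begin{equation}\label{QB}
Gf-c\eta_x=\partial_xQ_1+\partial_yQ_2,\qquad\eta+cf_x=-B,
\end{equation}
where $(Q_1,Q_2,B)=\cN(v)$ is given by
\[
Q_i=\int_0^\eta({\rm e}^{zT}u)_i\,{\rm d}z,\qquad
B=c\sum_{j\ge1}\frac{\eta^j}{j!}(T^ju)_1+\frac12\biggl|\sum_{j\ge0}\frac{\eta^j}{j!}T^ju\biggr|^2 .
\]
If we regard $F=(Q_1,Q_2,B)$ as given, then \eqref{QB} is solved by
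\begin{equation}\label{Af}
\begin{gathered}
A(k)\hat f={\rm i}k(\hat Q_1-c\hat B)+\partial_y\hat Q_2,\qquad A(k)=G(k)-c^2k^2,\\
\hat v=\cR(k)\hat F:=(-\hat B-{\rm i}ck\hat f,\ {\rm i}k\hat f,\ \partial_y\hat f,\ G\hat f).
\end{gathered}
\end{equation}
We will use the notation
\[
\jb k=|k|+\eps,\quad p(k)=(k_*-|k|)_++\eps,\quad e=(1,-c_0^{-1},0,0),\quad\ell F=c_0^2\bar B-c_0\bar Q_1.
\]

\begin{lemma}\label{l:R}
For small $\eps\ge0$ and $0<|k|<k_*-\eps$ we have
\[
\cR(k)=\frac{e\,\ell}{\gamma(k^2+4\eps^2)}+\cR_s(k)+\cR_r(k),
\]
where, for $0\le\rho\le\rho_0$,
\[
|\cR_sF|_{\rho_0}\le C\Bigl(\frac1{\jb k}+\frac1{p(k)}\Bigr)|F|_0,\qquad|\cR_rF|_\rho\le C(|F|_\rho+|\partial_yQ_2|_\rho).
\]
If $Q_2=0$, the term $1/\jb k$ can be omitted for the first two components of $\cR_sF$. The same bounds hold for $\eps\partial_k\cR_s$ and $\eps\partial_k\cR_r$.
\end{lemma}

\begin{proof}
We split $A^{-1}$ into the terms $(\cdot,Y_n)Y_n/(\lambda_n-c^2k^2)$ with $n\in\{0\}\cup I_*$ and a remainder. The remainder is analytic and bounded on $L^2$. By \eqref{ell} it gives $\cR_r$, in which we include the term $-\hat B$. The functions $Y_n$ and their derivatives are bounded in $|\cdot|_{\rho_0}$, again by \eqref{ell}. For $n\in I_*$, \eqref{mono} yields $\lambda_n-c^2k^2\ge p(k)/C$. For $n=0$ we have
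\[
c^2-\lambda_0/k^2=\gamma(k^2+4\eps^2)+O(k^4)\ge\jb k^2/C,
\]
while $Y_0-1$, $\partial_yY_0$, and $GY_0$ are $O(k^2)$. Inserting these relations into \eqref{Af} gives the result.
\end{proof}

\section{Estimates of the nonlinear terms}\label{s:nl}
We put $a=\pi/(2\eps)$, so that $\hat\eta_K=2\gamma k/\sinh(ak)$ and
\begin{equation}\label{etaK}
0\le{\rm e}^{a|k|}\hat\eta_K\le4\gamma\jb k .
\end{equation}
We look for an approximate solution with the same exponential decay in $k$. Let $R\ge1$ be a parameter with $R\eps\le1/8$. Until $R$ is fixed in Proposition \ref{p:fix}, constants are independent of both $\eps$ and $R$. Set
\[
m_n(k)=\frac{\jb k^{n-1}{\rm e}^{R|k|}}{(1+R\jb k)^{n+1}}\quad(1\le n\le7),\qquad m_n=R^{7-n}m_7\quad(n>7).
\]
Then $m_{n+1}\le m_n/R$ for all $n$. For $n\le6$ we also have $m_{n+1}\le\jb km_n$ and $\jb k^{n-1}\le Cm_n$. Further, let
\[
\delta=\frac{\rho_0}{20k_*},\qquad\rho(k)=\rho_0-\delta|k|,\qquad[v]_\rho(k)={\rm e}^{a|k|}\bigl(|\hat v(k)|_\rho+\eps|\partial_k\hat v(k)|_\rho\bigr).
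\]
Let $\Pi$ be the projection onto the modes $|l|\le1/(4\delta\eps)$. Let $\chi(k)$ be the even piecewise linear function equal to $1$ for $|k|\le k_*-2\eps$ and to $0$ for $|k|\ge k_*-\eps$.

We denote by $X_n$ the Banach space of real $v=\Pi v$ such that $\hat v$ is supported in $|k|\le k_*-\eps$, the components $v_0,v_1$ are even and $v_2,v_3$ are odd in $x$, and
\[
\|v\|_n=\sup_k\frac{p(k)\,[v]_{\rho(k)}(k)}{m_n(k)}<\infty .
\]
Note that $\|v\|_n\le R^{-1}\|v\|_{n+1}$. In terms of ${\rm e}^{a|k|}\hat v$, a product of $N$ functions is a convolution over $k_1+\dots+k_N=k$ with the kernel
\[
{\rm e}^{-a(\sigma-|k|)},\qquad\sigma=|k_1|+\dots+|k_N| .
\]
In these variables we also allow $\eps=0$. In that case the kernel is the indicator function of $\{\sigma=|k|\}$, so that for $k>0$ the product is the Volterra convolution $\int_0^kf(k')g(k-k'){\rm d}k'$. Moreover, $\Pi$ is the identity, $\eta_K$ is represented by $4\gamma|k|$, and only $0<|k|\le k_*$ is considered. The estimates below include this case.

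\begin{lemma}\label{l:conv}
If $1\le n_i\le4$ and $n=n_1+\dots+n_N$, then
\[
\int_{k_1+\dots+k_N=k}{\rm e}^{-(\sigma-|k|)/4\eps}\prod_im_{n_i}(k_i)\le C^Nm_n(k).
\]
\end{lemma}

\begin{proof}
By induction it suffices to take $N=2$ and $n_1,n_2\le7$. Put $t=(\sigma-|k|)/\eps$ and $\tilde m_n={\rm e}^{-R|k|}m_n$. We have ${\rm e}^{R\sigma}\le{\rm e}^{R|k|+t/8}$. In the region $|k_1|\ge|k_2|$ we have $\jb k/2\le\jb{k_1}\le(1+t)\jb k$, so that $\tilde m_{n_1}(k_1)\le C{\rm e}^{t/16}\tilde m_{n_1}(k)$. Since $t\ge(2|k_2|-|k|)_+/\eps$,
\[
\int\tilde m_{n_2}(k_2){\rm e}^{-t/16}{\rm d}k_2\le C\Bigl(\frac{\jb k}{1+R\jb k}\Bigr)^{n_2}.
\]
The other region is symmetric.
\end{proof}

By a monomial of degree $N\ge2$ we mean $\mathcal M=\prod_{i=1}^N\partial^{\alpha_i}v^i/|\alpha_i|!$ with $\sum|\alpha_i|\le N-1$, where each $v^i$ is a component of an element of $X_{n_i}$, $2\le n_i\le4$. The parts of degree $N$ of $Q_1$, $Q_2$, $B$, and also of $\partial_yQ_2$, are combinations of at most $C^N$ monomials with bounded coefficients.

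\begin{lemma}\label{l:mon}
With $n=\sum n_i$ and $P=C^N\prod\|v^i\|_{n_i}$ we have
\begin{align}
[\Pi\mathcal M]_{\rho(k)}&\le P\,m_{n-N+1}/p\qquad\text{for }|k|\le k_*,\label{Ma}\\
[\mathcal M]_{\rho_0/2}&\le P\min\{m_n/p,\ m_{n-1}\}\,{\rm e}^{(|k|-k_*)_+/2\eps}\qquad\text{for all }k.\label{Mb}
\end{align}
If $\mathcal M$ contains an $x$-derivative, then \eqref{Mb} holds with an additional factor $\jb k$.
\end{lemma}

\begin{proof}
At least one factor is not differentiated, and we let $\eps\partial_k$ act on it. Let $(k_i,l_i)$ be the frequencies of the factors and $l=\sum l_i$. We may assume that $|k_1|$ is the largest of the $|k_i|$, and we denote the second largest by $s$.

We first treat the factors $1/p(k_i)$. With $\tau=\sigma-\min\{|k|,k_*\}$ we have $p(k)+s\le p(k_1)+\tau\le(1+\tau/\eps)p(k_1)$. If $j$ of the other $|k_i|$ exceed $2k_*/3$, then $\tau\ge jk_*/3$, so that $\eps^{-j}\le C^j{\rm e}^{\tau/4\eps}$. Therefore
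\begin{equation}\label{W1}
\prod_i\frac1{p(k_i)}\le\frac{C^N{\rm e}^{\tau/2\eps}}{p(k)+s}.
\end{equation}
Since $\rho(k_i)\ge0.95\rho_0$, we also have
\begin{equation}\label{W2}
{\rm e}^{\rho_0|l|/2}\prod_i\frac{(1+|l_i|)^{|\alpha_i|}}{|\alpha_i|!}\le C^N\prod_i{\rm e}^{\rho(k_i)|l_i|}.
\end{equation}
Now $p(k)+s\ge\jb{k_i}$ for $i\neq1$, and $m_{n_i}(k_i)/\jb{k_i}\le m_{n_i-1}(k_i)$. Thus \eqref{Mb} follows from \eqref{W1}, \eqref{W2}, and Lemma \ref{l:conv}. For an $x$-derivative we use in addition $|k_i|\le4\jb k{\rm e}^{(\sigma-|k|)/4\eps}$. The total exponent used is at most $(\sigma-|k|)/\eps$, which the kernel absorbs because $a>1/\eps$.

To prove \eqref{Ma}, put $\sigma'=\min\{\sigma,2k_*\}$. Then $\sigma'-|k_i|\ge s$ for every $i$, and $\delta\eps|l|,\ \delta\eps|l_i|\le1/4$. Hence
\[
\rho(k)|l|\le\rho(\sigma')\sum_i|l_i|+\frac{\sigma-|k|}{4\eps}\le\sum_i\bigl(\rho(k_i)-\delta\jb s\bigr)|l_i|+\frac N4+\frac{\sigma-|k|}{4\eps}.
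\]
We have $(1+|l_i|)^j{\rm e}^{-\delta\jb s|l_i|}/j!\le C(\delta\jb s)^{-j}$. So all the derivatives together cost at most $C^N\jb s^{1-N}\le C^N\prod_{i\ne1}\jb{k_i}^{-1}$. This lowers $N-1$ of the indices $n_i$ by one, and we conclude by \eqref{W1} and Lemma \ref{l:conv}.
\end{proof}

\section{Approximate solutions}\label{s:as}
In view of \eqref{Af}, we consider the truncated equation
\begin{equation}\label{trunc}
v=\chi\Pi\,\cR\,\Pi\,\cN(v).
\end{equation}
We write it as $v=\chi K(v)+\cF(v)$, where
\[
K(v)=e\,\gamma^{-1}(4\eps^2-\partial_x^2)^{-1}q(v),\qquad q(v)=\overline{\tfrac12c_0^2|u|^2-c_0v_0v_1}.
\]
Since $\gamma(4\eps^2\eta_K-\eta_K'')=\frac32\eta_K^2$, we have $K(\eta_Ke)=\eta_Ke$. We put $v^{(0)}=\chi\eta_Ke$.

\begin{lemma}\label{l:F}
If $v,v'$ lie in a given ball of $X_2$ and $R$ is sufficiently large, then $\|\cF(v)-\cF(v')\|_4\le C\|v-v'\|_3$. Moreover, the norms
\[
\|v^{(0)}\|_2,\qquad\|\cF(v^{(0)})\|_3,\qquad\|\chi K(v^{(0)})-v^{(0)}\|_4
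\]
are bounded, and so are the norms $\|\cdot\|_4$ of the first two components of $\cF(v^{(0)})$.
\end{lemma}

\begin{proof}
In each monomial of degree $N$ in the difference we measure $v-v'$ in $X_3$ and the other factors in $X_2$, so that $n=2N+1$. For the term $\cR_r$ we use \eqref{Ma}, where $n-N+1=N+2\ge4$. For $\cR_s$ we use the first alternative in \eqref{Mb} for the factor $1/\jb k$ and the second for the factor $1/p$. It remains to estimate $(\ell\cN-q)/(k^2+4\eps^2)$. The numerator consists of monomials with $N\ge3$, for which $n\ge7$, and of a multiple of $\overline{v_0\partial_xv_3}$, to which the last assertion of Lemma \ref{l:mon} applies. Each term is thus bounded by $Cm_4/p$. The sum over $N$ converges for large $R$ because $m_{n+1}\le m_n/R$.

The function $v^{(0)}$ depends neither on $y$ nor on $R$, and its last two components vanish. Applying \eqref{Mb} with one fixed value of $R$, we get $[\cN(v^{(0)})]_0\le C\jb k^3$ and $[\ell\cN(v^{(0)})-q(v^{(0)})]_0\le C\jb k^5$ for $|k|\le k_*$. Also $Q_2=0$. Lemma \ref{l:R} now gives the bounds for $\cF(v^{(0)})$. Finally, $(\chi\eta_K)^2-\eta_K^2$ contains a factor with frequencies $|k_1|\ge k_*-2\eps$. By \eqref{etaK}, its size $[\,\cdot\,]_0$ is exponentially small in $1/\eps$ for $|k|\le k_*/2$ and bounded for $|k|\le k_*$.
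\end{proof}

The derivative of $K$ at $v^{(0)}$ is $K'w=e\,\cV\xi(w)$, where
\[
\xi(w)=\tfrac13(\bar w_0-2c_0\bar w_1),\qquad\cV\omega=3\gamma^{-1}(4\eps^2-\partial_x^2)^{-1}\bigl((\chi\eta_K)\,\omega\bigr),\qquad\xi(e)=1.
\]
We will use the known fact that the $L^2$ solutions of
\begin{equation}\label{linkdv}
4U-U''=12\sech^2X\ U
\end{equation}
are the multiples of $\sech^2X\tanh X$. See \cite{FH}, or \cite[Section 5]{CI}, where a fundamental system is written out.

\begin{lemma}\label{l:inv}
For sufficiently small $\eps\ge0$, the operator $I-\chi K'$ has a uniformly bounded inverse on $X_4$.
\end{lemma}

\begin{proof}
The equation $w-\chi K'w=g$ reduces to $\omega-\chi\cV\omega=\xi(g)$ for the even function $\omega=\xi(w)$. Let $\|g\|_4\le1$. The function $m_4/(\jb k^3p)$ is uniformly comparable to a nondecreasing function $\mu$ of $|k|$, with $\mu(0)$ of order one and $\mu(k')\le C{\rm e}^{(|k'|-|k|)/\eps}\mu(k)$ for $|k'|\ge|k|$. Suppose that ${\rm e}^{a|k|}|\hat\omega|\le\jb k^3\mu$. We use \eqref{etaK} and
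\[
12\int_0^{|k|}(|k|-k'+\eps)(k'+\eps)^3{\rm d}k'\le\frac35(|k|+2\eps)^5.
\]
When $k'$ is not between $0$ and $k$, the kernel decays like ${\rm e}^{-\pi/\eps}$ raised to the distance of $k'$ from that interval. We obtain
\begin{equation}\label{35}
{\rm e}^{a|k|}|\widehat{\cV\omega}|\le\Bigl(\frac35+\frac{C\eps}{\jb k}\Bigr)\jb k^3\mu .
\end{equation}
This settles the case $\eps=0$.

Let $\eps>0$. In the variable $X=\eps x$, the operator $\chi\cV$ converges in norm on $L^2$ to the compact operator $12(4-\partial_X^2)^{-1}\sech^2X$. The kernel of \eqref{linkdv} is odd, so there is a unique even solution $\omega$, and $\|\hat\omega\|_{L^2}\le C\eps^{7/2}$. The equation then gives $|\hat\omega|\le C\eps^3$. This is the required bound for $|k|\le L\eps$, for any fixed $L$. We now regard that part of $\hat\omega$ as given. For large $L$, the equation on $|k|\ge L\eps$ is a contraction both in $L^2$ and, by \eqref{35}, in the weighted supremum norm. Hence the bound holds for all $k$. In $\eps\partial_k\widehat{\cV\omega}$ the derivative falls on the multiplier or on $\chi\hat\eta_K$, so that the same bound follows for $\eps\partial_k\hat\omega$.
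\end{proof}

\begin{proposition}\label{p:fix}
For a sufficiently large fixed $R$ and all small $\eps\ge0$, equation \eqref{trunc} has a solution $v_\eps=v^{(0)}+\cF(v^{(0)})+w_\eps$ with $\|w_\eps\|_4\le C$. Let $V$ be the solution for $\eps=0$. If $\eps\to0$ and $k_\eps=k_*+O(\eps^2)$, then
\begin{equation}\label{limit}
{\rm e}^{ak_*}\widehat{\cN(v_\eps)}(k_\eps)\to\cN(V)(k_*)\quad\text{in the norm }|\cdot|_{\rho_0/4}.
\end{equation}
\end{proposition}

\begin{proof}
The equation for $w$ is
\[
(I-\chi K')w=\chi K(v^{(0)})-v^{(0)}+\chi K'\cF(v^{(0)})+\chi K(v-v^{(0)})+\cF(v)-\cF(v^{(0)}).
\]
If $\|w\|_4\le C_1\le R$, then $\|v-v^{(0)}\|_3$ is bounded independently of $C_1$. By Lemma \ref{l:F} and \eqref{Mb}, the right-hand side is then bounded in $X_4$ independently of $C_1$, and its Lipschitz constant in $w$ is $O(1/R)$. We choose first $C_1$ and then $R$, and apply Lemma \ref{l:inv} and the contraction mapping principle. The iterates starting from $w=0$ converge uniformly in $\eps$.

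Along a sequence $\eps\to0$, we say that a bounded family $v_\eps\in X_2$ converges if ${\rm e}^{a|k|}\hat v_\eps(k,l)$ converges for every $l$ and almost every $k$. By \eqref{W1} and \eqref{W2}, the integrands of the monomials are uniformly bounded, and their sums over the $l_i$ and over $N$ have uniformly small tails in $|\cdot|_{\rho_0/4}$. The bounded convergence theorem shows that $K$ and $\cF$ preserve convergence, with the limit given by the operators for $\eps=0$. Since translations are continuous in measure, it also gives \eqref{limit} for any convergent family.

The inverse of $I-\chi K'$ preserves convergence as well. Indeed, by Fatou's lemma the function $D=\limsup|{\rm e}^{a|k|}\hat\omega_\eps-\omega_0|$ satisfies $D\le\cV|_{\eps=0}D$, and \eqref{35} gives $D=0$. Therefore every iterate converges, and so does $v_\eps$.
\end{proof}

The solution $V$ does not depend on the choice of $d$ and $R$. Indeed, two such solutions lie in a fixed ball for the smaller $d$ and every larger $R$, and the map is a contraction on this ball for large $R$. The same argument gives uniqueness on every smaller interval $|k|<k_0$. With $(Q_1,Q_2,B)=\cN(V)(k_*)$ we define the \emph{Stokes constant} by
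\begin{equation}\label{defS}
S(\Omega)=(S_n)_{n\in I_*},\qquad S_n=\bigl({\rm i}k_*(Q_1-c_0B)+\partial_yQ_2,\ Y_n(k_*)\bigr).
\end{equation}
From now on $R$ is fixed. We put $\Sigma=\mathbf R\times(0,\pi)$ and $e_1=(1,0,0)$.

\begin{proposition}\label{p:app}
For small $\eps>0$ there exist $\eta_a$, even in $x$, and $\phi_a$ with the following properties. The function $\phi_a$ is harmonic up to the level $z=\rho_0/4$, satisfies the condition on the walls and the bottom, and has $\nabla\phi_a\in L^2$. For $|\alpha|\le3$ and $-d/2\le z\le\rho_0/4$,
\begin{equation}\label{appb}
|\partial^\alpha(\eta_a-\eta_K)|+|\partial^\alpha(\nabla\phi_a+c_0^{-1}\eta_Ke_1)|\le\frac{C\eps^3}{1+\eps|x|}.
\end{equation}
The pair satisfies \eqref{QB} with $\cN$ replaced by $\cN+r$, where $r=(r_1,r_2,r_B)=-(1-\chi)\cN(v_\eps)+r'$ and
\begin{equation}\label{res}
\|(1+\eps|x|)r\|_{H^1(\Sigma)}\le C\eps^{1/2}{\rm e}^{-ak_*},\qquad\|(1+\eps|x|)r'\|_{H^1(\Sigma)}\le C{\rm e}^{-2k_*/\eps}.
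\end{equation}
\end{proposition}

\begin{proof}
Put $\tilde v=\chi\cR\Pi\cN(v_\eps)$, so that $v_\eps=\Pi\tilde v$, and let $\hat f$ be the corresponding function in \eqref{Af}. We define
\[
\eta_a=\tilde v_0,\qquad\phi_a=\int\bigl({\rm e}^{{\rm i}kx}\cP_k\hat f-(\hat f,1)\bigr){\rm d}k,
\]
and extend $\phi_a$ to $z>0$ by its Taylor series. Then $r=\chi\Pi\cN(v_\eps)-\cN(\tilde v)$.

The modes removed by $\Pi$ satisfy $\rho_0|l|>5k_*/\eps$. Hence $(1-\Pi)\tilde v$ and its $k$-derivative are $O(\eps^{-C}{\rm e}^{-2.25k_*/\eps})$ in $|\cdot|_{\rho_0/2}$. By \eqref{Mb}, the same bound holds for $(1-\Pi)\cN(v_\eps)$ in $|\cdot|_{\rho_0/4}$. The series for $\cN(\tilde v)-\cN(v_\eps)$ converges geometrically in the latter norm, since the elevations are $O(\eps^2)$. This gives the estimate of $r'$. The estimate of $r$ follows from the second alternative in \eqref{Mb}, integrated over $|k|\ge k_*-2\eps$. Finally, \eqref{appb} follows from $\|v_\eps-v^{(0)}\|_3\le C$, from $\cP_k1=1+O(k^2)$, and from $\int\jb k^2{\rm e}^{-(a-R)|k|}{\rm d}k=O(\eps^3)$.
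\end{proof}

\section{Reduction of the problem}\label{s:red}
In this section and the next, $(\eta,\phi)$ denotes a sequence of solutions of KdV type with a fixed constant $M$ and with $\eps\to0$. Differentiating Bernoulli's equation in $y$ at a wall, we obtain $\eta_y(1+O(\eps^2))=0$. Thus the even extensions are $C^2$ near the surface, and Sobolev norms on $\Sigma$ will refer to the periodic extensions. We compare $(\eta,\phi)$ with a pair $(\eta_a,\phi_a)$ in two cases.
\begin{itemize}
\item[(A)] The pair is zero. We put $r=0$, $\varrho=0$, and $\eta_*=0$.
\item[(B)] The pair is that of Proposition \ref{p:app}. We put $\varrho=\eps^{1/2}{\rm e}^{-ak_*}$ and $\eta_*=\eta_K$.
\end{itemize}
In both cases let
\[
\zeta=\eta-\eta_a,\qquad\psi=\phi-\phi_a,\qquad E=\|\zeta\|_{L^2(\Sigma)}+\|\nabla\psi\|_{L^2(D_\eta)},\qquad\Theta=E+\eps^{-2}\varrho .
\]
The function $\psi$ is harmonic in $D_\eta$ and satisfies the condition on the walls and the bottom. On $z=\eta$ we put $\Psi=\psi$ and $\nu=\psi_z-\eta_x\psi_x-\eta_y\psi_y$. Subtracting the equations, we obtain the exact relations
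\begin{align}
\nu&=c\zeta_x+\partial_xQ_1'+\partial_yQ_2',\qquad Q_i'=b_i\zeta-r_i,\label{d1}\\
(ce_1+\nabla\phi)\cdot\nabla\psi&=-(1+b_3)\zeta+r_B+\tfrac12|\nabla\psi|^2.\label{d2}
\end{align}
Here $b_1,b_2,b_3$ are the averages of $\partial_x\phi_a$, $\partial_y\phi_a$, and $\partial_z(c\partial_x\phi_a+\frac12|\nabla\phi_a|^2)$ over $z$ between $\eta_a$ and $\eta$. We can also write \eqref{d2} as
\begin{equation}\label{d3}
c\Psi_x+\zeta=-B',\qquad B'=\tfrac12\nabla(\phi+\phi_a)\cdot\nabla\psi-c\eta_x\psi_z+b_3\zeta-r_B .
\end{equation}
The coefficients $b_i$, $\nabla\eta$, $\nabla\phi$, $\nabla\phi_a$ and their first derivatives are $O(\eps^2/(1+\eps|x|))$. Moreover, $b_1+\eta_*/c_0$, $b_2$, and $b_3$ are $O(\eps^3)$.

\begin{lemma}\label{l:vir}
We have $\|\zeta\|^2+\|\psi_y\|^2+\|\psi_z\|^2-\|\psi_x\|^2=O(\eps\Theta^2)$, where the norms are those of $L^2(\Sigma)$ and $L^2(D_\eta)$.
\end{lemma}

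\begin{proof}
Let $\theta(z)$ be smooth, equal to $1$ for $z\ge-d/4$ and to $0$ for $z\le-d/2$. The vector field $x(ce_1+\theta\nabla\phi)$ is tangent to $\partial D_\eta$, and its Jacobian matrix is $ce_1\otimes e_1+O(\eps)$. We multiply $\Delta\psi=0$ by the derivative of $\psi$ along this field. This is allowed near the Lipschitz part of the boundary, where $\psi_x\in H^1_{\rm loc}$ by translation invariance. We get Rellich's identity
\[
\int_\Sigma x\,\nu\,(ce_1+\nabla\phi)\cdot\nabla\psi=\frac c2\bigl(\|\psi_x\|^2-\|\psi_y\|^2-\|\psi_z\|^2\bigr)+O(\eps E^2).
\]
We insert \eqref{d2} on the left. By \eqref{d1} and an integration by parts,
\[
-\int_\Sigma x(1+b_3)\zeta\nu=\frac c2\|\zeta\|^2+O(\eps E^2+\eps^{-1}\varrho E).
\]
With $j=r_B+\frac12|\nabla\psi|^2$, Green's formula gives
\[
\int_\Sigma xj\nu=\int_{D_\eta}\nabla(x\theta j)\cdot\nabla\psi=O(\eps E^2+\eps^{-1}\varrho E).
\]
To justify these calculations at infinity, we replace $x$ by compactly supported cutoffs of $x$ with uniformly bounded derivatives.
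\end{proof}

We now flatten the domain by putting $\psi^\flat(x,y,z)=\psi(x,y,z+\theta(z)\eta)$ on $D_0=\mathbf R\times\Omega$. For every test function $\varphi$,
\begin{equation}\label{weak}
\int_{D_0}(\nabla\psi^\flat+H)\cdot\nabla\varphi=\int_\Sigma\nu\varphi,\qquad|H|\le\frac{C\eps^2|\nabla\psi^\flat|}{1+\eps|x|},
\end{equation}
where the first component of $H$ is $H_1=\theta'\eta\psi^\flat_x-\theta\eta_x\psi^\flat_z$. It follows that $\nu$ and $\nabla\Psi$ are $O(E)$ in $H^{-1/2}(\Sigma)$. The same is then true of the trace of $\nabla\psi$, which is a combination of them with $C^1$ coefficients.

The transform $\hat\Psi=\widehat{\Psi_x}/({\rm i}k)$ is defined for almost every $k$. Testing \eqref{weak} with ${\rm e}^{-{\rm i}kx}\cP_kY$ and using \eqref{d1} and \eqref{d3}, we arrive at
\begin{equation}\label{Ag}
A(k)\hat\Psi=g:={\rm i}k(\hat Q_1'+J_1-c\hat B')+\partial_y\hat Q_2'+J_2,
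\end{equation}
where
\[
(J_1,Y)=\frac1\pi\int_\Omega\hat H_1\cP_kY,\qquad(J_2,Y)=-\frac1\pi\int_\Omega(\hat H_2,\hat H_3)\cdot\nabla\cP_kY.
\]
Let $g_r=-{\rm i}k(\hat r_1-c\hat r_B)-\partial_y\hat r_2$ be the part of $g$ which comes from $r$. The coefficients multiplied by $x$ are $O(\eps)$ in $C^1$. Hence, for each fixed $k_1>0$, we have in $L^2(|k|\le k_1;H^{-1}_y)$
\begin{equation}\label{gb}
\|g-g_r\|+\eps\|\partial_k(g-g_r)\|\le C\eps^2E,\qquad\|g_r\|+\eps\|\partial_kg_r\|\le C\varrho .
\end{equation}

\begin{lemma}\label{l:red}
There is a real function $w(x)$ such that
\begin{gather}
\|\zeta+c_0w\|_{L^2(\Sigma)}+\|\nabla\psi^\flat-we_1\|_{L^2(D_0)}=o(\Theta),\label{red1}\\
\gamma(4\eps^2w-w'')={\bf1}_{|D_x|\le\sqrt\eps}\,(Ww)+o(\eps^2\Theta)\quad\text{in }L^2(\mathbf R),\label{red2}
\end{gather}
where $W=\bar\eta-\frac12c_0\overline{\phi_x|_{z=\eta}}+\frac32\eta_*$. Moreover, $(g(k),Y_n(k))=0$ whenever $k>0$ and $\lambda_n(k)=c^2k^2$.
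\end{lemma}

\begin{proof}
We have $(\lambda_n-c^2k^2)(\hat\Psi,Y_n)=(g,Y_n)$. Away from $k=0$, the function $(\hat\Psi,Y_n)$ is locally in $L^2$ and the right-hand side is locally in $H^1$. This proves the last assertion.

Fix $k_1$ such that $c_0^2k_1^2$ is not an eigenvalue of $G(k_1)$. On $0<k\le k_1$, only finitely many of the functions $\lambda_n-c^2k^2$ with $n\ge1$ come near zero, and their zeros are uniformly simple by \eqref{mono}. For these we use Hardy's inequality $\|F/(k-k_0)\|_{L^2}\le2\|F'\|_{L^2}$, valid when $F(k_0)=0$. On the span of the remaining $Y_n$ with $n\ge1$, the inverse of $A$ is bounded from $H^{-1}$ to $L^2$. By \eqref{gb}, the part of $\hat\Psi$ orthogonal to $Y_0$ is therefore $O(\eps\Theta)$ in $L^2(|k|\le k_1;L^2_y)$.

For the component along $Y_0$, \eqref{low} and \eqref{Ag} give
\begin{equation}\label{zero}
(c^2-\lambda_0/k^2)\,{\rm i}k(\hat\Psi,Y_0)=(\hat Q_1'+J_1-c\hat B',Y_0)+k\,O_{L^2}(\eps^2\Theta),
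\end{equation}
and the right-hand side is $O(\eps^2\Theta)$ in $L^2$. We define $\hat w={\rm i}k(\hat\Psi,Y_0)$ for $|k|\le\sqrt\eps$ and $\hat w=0$ otherwise. Then $\|(k^2+\eps^2)\hat w\|_{L^2}\le C\eps^2\Theta$, and the part of $\Psi_x-w$ with $|k|\le k_1$ is $O(\eps\Theta)$ in $L^2$. By \eqref{d3}, the part with $|k|>k_1$ is at most $C(k_1^{-1/2}+\eps^2)\Theta$ in $H^{-1/2}$, with $C$ independent of $k_1$. Since $k_1$ can be taken arbitrarily large,
\begin{equation}\label{weakc}
\Psi_x-w=o(\Theta),\qquad\zeta+c_0w=o(\Theta)\qquad\text{in }H^{-1/2}(\Sigma).
\end{equation}

By \eqref{weak}, the gradients of $\psi^\flat$ and of the harmonic extension of $\Psi$ differ by $O(\eps^2\Theta)$ in $L^2$. The harmonic extension is bounded from $H^{-1/2}(\Sigma)$ to $L^2(D_0)$, by duality and $H^2$ regularity near the flat top of $D_0$. Together with $\cP_k1=1+O(k^2)$, this gives $\psi^\flat_x-w=o(\Theta)$ in $L^2(D_0)$. Thus
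\[
\|\psi_x\|^2=|\Omega|\,\|w\|^2_{L^2(\mathbf R)}+o(\Theta^2).
\]
On the other hand, \eqref{weakc} and $\|w\|_{H^1}\le C\Theta$ yield
\[
\|\zeta\|^2=\|\zeta+c_0w\|^2+\pi c_0^2\|w\|_{L^2(\mathbf R)}^2+o(\Theta^2).
\]
Since $|\Omega|=\pi c_0^2$, Lemma \ref{l:vir} proves \eqref{red1}.

It follows from \eqref{red1} and \eqref{d1} that $\Psi_y$ and $\nu$ are $o(\Theta)$ in $H^{-1}(\Sigma)$. Hence the trace of $\nabla\psi-we_1$ is $o(\Theta)$ in this space, on which multiplication by $C^1$ functions is bounded. For $|k|\le\sqrt\eps$ we have $\hat r=\hat r'$, which is $o(\varrho)$ in case (B). Therefore, up to errors $o(\eps^2\Theta)$ in $L^2(|k|\le\sqrt\eps)$, the terms $(\hat Q_1',Y_0)$, $(J_1,Y_0)$, and $(\hat B',Y_0)$ are the Fourier transforms of
\[
\eta_*w,\qquad\bar\eta w,\qquad\tfrac12\bigl(\overline{\phi_x|_{z=\eta}}-\eta_*/c_0\bigr)w,
\]
respectively. Now \eqref{zero} gives \eqref{red2}.
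\end{proof}

\section{Nonexistence of small amplitude solitary waves}\label{s:non}
We now prove Theorem \ref{thm1}. Suppose that the solutions in the sequence of Section \ref{s:red} are nontrivial, so that $\Theta>0$ in both cases. We pass to subsequences freely. Put
\[
U_\eps(X)=\frac{w(X/\eps)}{\eps^{1/2}\Theta},\qquad W_\eps(X)=\eps^{-2}W(X/\eps).
\]
Then $U_\eps$ is bounded in $L^2$ and $|W_\eps|\le C/(1+|X|)$. The operator $(4-\partial_X^2)^{-1}(1+|X|)^{-1}$ is compact on $L^2$. By \eqref{red2} we may thus assume that $U_\eps\to U$ in $L^2$ and $W_\eps\to W_0$ weakly-$*$ in $L^\infty$. From \eqref{red1} and \eqref{red2} we obtain
\begin{equation}\label{lim}
\gamma(4U-U'')=W_0U,\qquad E/\Theta\to2\sqrt\pi c_0\|U\|_{L^2}.
\end{equation}

We first take case (A). Here $\Theta=E$, so that $U\ne0$. By \eqref{red1} and \eqref{class} we have $E\le C\|\eta\|_{L^2}\le C\eps^{3/2}$, and we may assume that $\eps^{-3/2}E\to\kappa$. Put $Z=-c_0\kappa U$. It follows from \eqref{weakc} that, in the variable $X$,
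\begin{equation}\label{prof}
\eps^{-2}\bar\eta\rightharpoonup Z,\qquad\eps^{-2}\overline{\phi_x|_{z=\eta}}\rightharpoonup-Z/c_0.
\end{equation}
Hence $W_0=\frac32Z$, and \eqref{lim} shows that $\kappa\ne0$. Thus $Z$ is a nontrivial $H^2$ solution of $\gamma(4Z-Z'')=\frac32Z^2$. Consequently $Z=Z_0(\cdot-X_0)$ for some $X_0$, where $Z_0=4\gamma\sech^2X$.

The function $s\mapsto\int Z(X+s)Z_0'(X){\rm d}X$ changes sign at $s=X_0$. By the intermediate value theorem, we can translate each solution by $(X_0+o(1))/\eps$ in such a way that
\begin{equation}\label{orth}
\int\bar\eta\,\eta_K'\,{\rm d}x=0.
\end{equation}
The translated solutions satisfy \eqref{class} with a larger $M$, and \eqref{prof} with $Z=Z_0$.

We next apply case (B) to the translated solutions. Now $W_0=3Z_0$, so that $U$ solves \eqref{linkdv} and is a multiple of $Z_0'$. Since $\eta_a$ is even in $x$, \eqref{orth} and \eqref{red1} give $\int UZ_0'=0$. Therefore $U=0$, and \eqref{lim} yields $E=o(\Theta)$, that is,
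\begin{equation}\label{small}
E=o(\eps^{-3/2}{\rm e}^{-ak_*}).
\end{equation}

Finally, choose $n\in I_*$ with $S_n\ne0$. By \eqref{mono}, the equation $\lambda_n=c^2k^2$ has a root $k_\eps=k_*+O(\eps^2)$, and by Lemma \ref{l:red} we have $(g,Y_n)=0$ there. Since $\chi(k_\eps)=0$, it follows from \eqref{limit} and \eqref{res} that
\[
(g_r,Y_n)(k_\eps)={\rm e}^{-ak_*}(S_n+o(1)).
\]
On the other hand, \eqref{gb}, \eqref{small}, and the inequality $\|F\|_{L^\infty}^2\le C\|F\|_{L^2}\|F\|_{H^1}$ give
\[
|(g-g_r,Y_n)(k_\eps)|\le C\eps^{3/2}E=o({\rm e}^{-ak_*}).
\]
Hence $S_n=0$, which is a contradiction. This proves Theorem \ref{thm1}.

In Section \ref{s:red} and in the present section we did not use that $k_*$ is the smallest resonance. The approximate solution and $Y_n$ extend by reflection to the wider channels of Remark \ref{rem:sym}, and $c_0$ and $\gamma$ are unchanged. Thus the same argument proves that remark.

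\section{Nonvanishing of the Stokes constant}\label{s:S}
In this section $\eps=0$, $\Omega=\Omega_h$, and $A=G-c_0^2k^2$. Let $\cS$ be the set of $h\in\mathcal H$ for which $I_*$ has exactly one element. It contains the constant functions. On $\cS$ the Stokes constant is a number $S(h)$, determined up to the sign of the eigenfunction.

\begin{lemma}\label{l:an}
The set $\cS$ is open, and $S$ is locally an analytic function on it.
\end{lemma}

\begin{proof}
We map the domains $\Omega_h$ onto a fixed one by stretching the part $z<-d$ vertically. The coefficients of \eqref{form} are then holomorphic in $h$, and Lemma \ref{l:G} holds uniformly in a complex neighborhood of a given profile. Near a point of $\cS$, the quantities $c_0$, $\gamma$, $k_*$ and the eigenfunction at $k_*$ are therefore holomorphic.

Put $k=k_*t$ and use a fixed value of $Rk_*$. Then the spaces $X_n$ and the operator $\cV$ do not depend on $h$. For $0\le t\le1$, the only poles of $A^{-1}$ are at $t=0$ and $t=1$. In the proof of Lemma \ref{l:R} we may replace the term with $n\in I_*$ by its polar part at $t=1$. The three parts of $\cR$ are then holomorphic in $h$ and satisfy the same bounds. Hence the iterates in Proposition \ref{p:fix} are holomorphic and converge uniformly, and \eqref{Mb} shows that \eqref{defS} is holomorphic.
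\end{proof}

The next lemma is an instance of the von Neumann--Wigner rule that eigenvalue crossings have codimension two. We verify the required transversality at a corner of the cross-section.

\begin{lemma}\label{l:conn}
The set $\cS$ is dense in $\mathcal H$ and connected.
\end{lemma}

\begin{proof}
We call $h$ regular if there are no nonzero real $f_1,f_2\in\ker A(k_*)$ such that both $(\partial_kAf_1,f_2)$ and the linear functional $(\partial_hAf_1,f_2)$ vanish. By \eqref{mono}, $\partial_kA$ is negative definite on the kernel, so that every $h\in\cS$ is regular. By compactness the regular profiles form an open set.

We claim that $h$ is regular if it is linear near an endpoint of $[0,\pi]$ and the bottom meets the wall there at an angle $\pi/\alpha$ with $\alpha$ irrational. Otherwise, put $F_i=\cP_{k_*}f_i$ and use polar coordinates $(r,\vartheta)$ at the corner, with $\vartheta=0$ on the bottom. For variations $\dot h$ supported in the interior of the linear part, Hadamard's formula gives
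\[
(\partial_hA[\dot h]f_1,f_2)=\frac1\pi\int\dot h\,\bigl\{\partial_rF_1\partial_rF_2+k_*^2F_1F_2-k_*^2(f_1,f_2)\bigr\}{\rm d}y.
\]
Hence $\partial_rF_1\partial_rF_2+k_*^2F_1F_2$ is constant on the bottom near the corner. We expand in modified Bessel functions,
\[
F_i=\sum_{m\ge0}a_{i,m}I_{m\alpha}(k_*r)\cos m\alpha\vartheta .
\]
Let $m_i$ be the first index with $a_{i,m_i}\neq0$, which exists by unique continuation. The products with $m+m'=j$ contain only the powers $r^{j\alpha+2i}$ with $i\in\mathbf Z$, and these exponents are distinct for distinct $j$. The group with $j=m_1+m_2$ is a nonzero multiple of $I_{m_1\alpha}'I_{m_2\alpha}'+I_{m_1\alpha}I_{m_2\alpha}$, which is not constant. This contradiction proves the claim.

The profiles having such corners at both ends are dense. Any two of them are joined by two segments of regular profiles, through a profile which agrees with the first near $y=0$ and with the second near $y=\pi$. Thus the open set of regular profiles is dense and connected.

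Let $h$ be regular with $m=\dim\ker A(k_*)\ge2$. Near $(h,k_*)$, the restriction of $A$ to the spectral subspace of its $m$ small eigenvalues is represented by an analytic symmetric matrix. The three entries of a $2\times2$ principal block have independent differentials in $(h,k)$. Indeed, a linear relation between them is given by a symmetric matrix, which must be indefinite because $\partial_kA$ is definite. It is then the symmetric product of two vectors $f_1,f_2$, contrary to regularity. We solve one of the three equations for $k$. It follows that the nearby profiles with multiplicity $m$ lie in a submanifold of codimension two.

If we remove from a connected open set a closed subset which lies locally in such a submanifold, the rest is connected and dense. The multiplicity is upper semicontinuous, and hence bounded near any path of regular profiles. Removing the sets of multiplicity $m\ge2$ in decreasing order of $m$, we obtain the lemma.
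\end{proof}

\begin{lemma}\label{l:flat}
For a constant $h_0$ we have $S(h_0)=0$ and
\[
\frac{\rm d}{{\rm d}s}S(h_0+sb)\Big|_{s=0}=C(h_0)\int_0^\pi b\cos y\,{\rm d}y,
\]
where $C(h_0)$ is analytic on $(0,\infty)$ and is nonzero for small $h_0$.
\end{lemma}

\begin{proof}
For a flat bottom, $V$ is independent of $y$ and the eigenfunction at $k_*$ is $\sqrt2\cos y$. Hence $S(h_0)=0$. We rescale lengths so that the depth is $1$ and the width is $\pi/\beta$, where $\beta=h_0$. By uniqueness, $V$ does not depend on $\beta$. Proposition \ref{p:fix}, for one fixed width, gives for small $k>0$
\begin{equation}\label{Vflat}
V_0=\tfrac43k+O(k^3),\qquad V_1=-\tfrac43k+O(k^3),\qquad V_2=0,\qquad V_3=O(k^2).
\end{equation}
On the mode $\cos\beta y$ the operator $A$ acts as $A_1=\kappa\tanh\kappa-k^2$, where $\kappa^2=k^2+\beta^2$. As $\beta\to0$ we have $k_*^4\sim3\beta^2$, and ${\rm d}A_1/{\rm d}(k^2)=-\frac23k^2+O(k_*^4)$ for $k\le k_*$. Therefore
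\[
A_1=\tfrac13k_*^4(1-t^4)(1+O(k_*^2)),\qquad t=k/k_*\in[0,1].
\]

A dot will denote the amplitude of the mode $\cos\beta y$ in the derivative with respect to $s$ (of the mode $\sin\beta y$ for $y$-components). The variations of $c_0$ and $k_*$ produce only terms independent of $y$, and do not contribute. By Hadamard's formula, $\dot G$ acts on constants as multiplication by $k^2/(\cosh k\cosh\kappa)$ times the coefficient of $\cos\beta y$ in $b$. This is the only way in which $b$ enters, and we normalize this coefficient to be $1$. Differentiating \eqref{Af}, we obtain
\begin{equation}\label{dot}
A_1\dot V_1=-\dot GV_1-k^2(\dot Q_1-\dot B)+{\rm i}k\beta\dot Q_2,
\end{equation}
together with
\[
\dot V_0=-\dot V_1-\dot B,\qquad{\rm i}k\dot V_2=-\beta\dot V_1,\qquad{\rm i}k\dot V_3=\kappa\tanh\kappa\,\dot V_1+\dot GV_1.
\]
We also differentiate \eqref{defS} and the relation $AY=0$ for the eigenfunction $Y$ at $k_*$. This shows that the derivative of $S$ is a nonzero multiple of the right-hand side of \eqref{dot} at $k=k_*$. The analyticity of $C(h_0)$ follows from Lemma \ref{l:an}.

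Let $\frac43k_*^3Z(t)$ be the right-hand side of \eqref{dot}, so that
\[
\dot V_1=\frac{4Z\,(1+O(k_*^2))}{k_*(1-t^4)}.
\]
The number $L=k_*\sup_t(1-t)|\dot V|$ is finite by the proof of Lemma \ref{l:an}. Using \eqref{Vflat} and $\int_0^t\frac{t-t'}{1-t'}{\rm d}t'\le t^2$, we find $|\dot Q_i|+|\dot B|\le Ck_*t^2L$. The leading terms of $Q_1-B$ are $V_0V_1-\frac12V_1^2$, and all the others gain a factor $k$. Hence
\[
\dot Q_1-\dot B=4\int_0^k(k-k')\dot V_1(k'){\rm d}k'+O(k_*^2L).
\]
Since $\beta=O(k_*^2)$, equation \eqref{dot} becomes
\begin{equation}\label{Z}
Z(t)=t^3-12t^2\int_0^t\frac{t-t'}{1-t'^4}Z(t'){\rm d}t'+O\bigl(k_*(1+L)t^2\bigr),\qquad0\le t\le1.
\end{equation}
In particular $|Z|\le Ct^2(1+L)$. The formulas for $\dot V_0$, $\dot V_2$, and $\dot V_3$ then give $L\le C\sup|Z|+Ck_*(1+L)$. The kernel in \eqref{Z} is bounded. By Gronwall's inequality, $L$ stays bounded as $\beta\to0$, and $Z$ converges uniformly to the solution $Z_\infty$ of \eqref{Z} without the error term.

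We write $Z_\infty=(1-t^4)\sum_{n\ge1}a_nt^{4n-1}$. Then $a_1=1$ and
\[
a_{n+1}=\Bigl(1-\frac{12}{4n(4n+1)}\Bigr)a_n=\frac{(n+1)(4n-3)}{n(4n+1)}a_n,
\]
so that $a_n=n/(4n-3)$. Consequently $Z_\infty(1)=\lim a_n=\frac14$, and $Z(1)\ne0$ for small $\beta$.
\end{proof}

We can now prove Theorem \ref{thm2}. By Lemmas \ref{l:an} and \ref{l:flat}, the function $S^2$ is analytic on $\cS$ and does not vanish identically. By Lemma \ref{l:conn} and the identity theorem, the set where it is nonzero is open and dense in $\cS$, and hence in $\mathcal H$. This gives (i). Taking for $\mathcal D$ the set of zeros of $C(h_0)$ in Lemma \ref{l:flat}, we obtain (ii).

\end{document}
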